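# Control of eigenfunctions and spectral gaps on hyperbolic manifolds of every dimension, and the entropy conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every compact hyperbolic manifold, semiclassical measures have full support, and every nontrivial damping makes regular waves decay exponentially. Every convex cocompact hyperbolic manifold has an essential spectral gap. These results follow from a fractal uncertainty principle for sets that may contain circles and spheres. We also prove the Anantharaman–Nonnenmacher entropy conjecture for Anosov manifolds of every dimension.

## 1. Introduction

Rivière [R1] studied the delocalization of damped eigenmodes on Anosov manifolds. He noted that no spectral gap was known for a general nontrivial damping. The best previous results on this problem and two related ones are as follows.

**Damping and supports.** On surfaces, full support of semiclassical measures and exponential decay are due to Dyatlov–Jin [DJ], Jin [Ji] and Dyatlov–Jin–Nonnenmacher [DJN]. In higher dimensions, the known gaps without geometric control require pressure conditions [Sc, No]. Using Cohen's uncertainty principle [Co], Kim–Miller [KM] showed that on a hyperbolic manifold the support contains the cosphere bundle of a compact totally geodesic submanifold of dimension at least two. This gives full support when there is no proper such submanifold. The complex hyperbolic analogue is in [ADM].

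**Resonances.** Bourgain–Dyatlov [BD] proved an essential gap for all convex cocompact surfaces. For quotients of $\mathbb H^{n+1}$, gaps were known under further assumptions: for example, a limit set of dimension below or near $n/2$ (see [DZ]), or one porous on lines (see [Co, KM, JZZ]).

**Entropy.** Anantharaman [An] proved that semiclassical measures on Anosov manifolds have positive entropy. Let $J^u=|\det d\varphi_1|_{E^u}|$, where $\varphi_t$ is the geodesic flow. In dimension $d$, with maximal expansion rate $\lambda_{\max}$, the bound of [AN, AKN] is
$$h_{KS}(\mu)\ge\int\log J^u\,d\mu-\tfrac{d-1}2\lambda_{\max}.$$
The right side can be negative. The bound $\frac12\int\log J^u\,d\mu$ was conjectured in [AN]. It was known in constant curvature and for surfaces [R2].

We prove three theorems. Manifolds are connected. Passing to a double cover, we take them oriented.

**Theorem 1.** *Let $M$ be a compact hyperbolic manifold of dimension $n+1\ge3$.*

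*(a) If $a\in C_c^\infty(T^*M)$ does not vanish identically on $S^*M$, then for small $h$ and all $u\in H^2(M)$,*
$$\|u\|\le C\|\mathrm{Op}_h(a)u\|+C\frac{\log(1/h)}h\|(-h^2\Delta-1)u\|.$$
*In particular, every semiclassical measure has support $S^*M$.*

*(b) Let $V\ge0$ be smooth and not identically zero. There is $\gamma>0$ such that*
$$\|(-\Delta-\tau^2-2i\tau V)^{-1}\|_{L^2\to L^2}\le 1$$
*when $|\operatorname{Im}\tau|\le\gamma$ and $|\operatorname{Re}\tau|$ is large. Consequently, solutions of $(\partial_t^2-\Delta+2V\partial_t)u=0$ with data in $H^{1+s}\times H^s$, $s>0$, have exponentially decaying energy.*

**Theorem 2.** *Let $M=\Gamma\backslash\mathbb H^{n+1}$, $n\geq 2$, be convex cocompact of infinite volume. For some $\beta>0$, the meromorphic continuation of $(-\Delta-n^2/4-\lambda^2)^{-1}$ has only finitely many poles in $\operatorname{Im}\lambda>-\beta$.*

**Theorem 3.** *Let $M$ be a compact manifold of any dimension with Anosov geodesic flow. Every semiclassical measure $\mu$ of Laplace eigenfunctions satisfies*
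$$h_{KS}(\mu)\ge\frac12\int\log J^u\,d\mu .$$

We do not prove Theorem 1 in variable curvature, and our gaps are not explicit.

The obstacle in Theorems 1 and 2 is that totally geodesic submanifolds destroy porosity on lines. Homogeneous dynamics confines this failure to a sparse family of spheres. On those spheres we use curvature instead, through a restriction estimate of Du–Zhang. Section 6, which proves Theorem 3, can be read independently.

The iteration over scales and the linearization of the phase follow [BD]. The use of words follows [An, DJ], and the use of Ratner theory follows [ADM, KM]. Lemma 5 is inspired by the FBI-transform proof of Kashiwara's watermelon theorem. The interpolation in Section 6 is a many-time version of the Hirschman and Maassen–Uffink arguments that underlie [AN].

### The uncertainty principle

Fix $n\ge2$. Write $E(r)$ for the open $r$-neighbourhood of $E\subset\mathbb R^n$.

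- A set $X$ is *$\nu$-porous on $[r_0,r_1]$* if every ball of radius $r\in[r_0,r_1]$ contains a ball of radius $\nu r$ disjoint from $X$.
- A set $Y$ is *$\sigma$-line-porous at $(y,r)$* if for every unit vector $\theta$ there is $t$ with $|t|\le r/\sigma$ and $B(y+t\theta,\sigma r)\cap Y=\emptyset$.
- A family $\mathcal S$ of round $(n-1)$-spheres is *$D$-sparse* if, for every $s>0$, each ball of radius $s$ meets at most $D$ members with radius in $[s/e,s]$.
- A set $Y$ is *$(\mathcal S,\ell,\sigma)$-admissible on $[r_0,r_1]$* if for all $y\in Y$ and $r\in[r_0,r_1]$, either $Y$ is $\sigma$-line-porous at $(y,r)$, or
$$y\in S(r)\ \text{ for some }S\in\mathcal S\text{ of radius at least }e^\ell r.\tag{S}$$

Porosity and admissibility pass to subsets. For $\chi\in C_c^\infty(\{x\ne y\})$ put
$$\mathcal B_hf(x)=h^{-n/2}\int_{\mathbb R^n}|x-y|^{i/h}\chi(x,y)f(y)\,dy.$$

**Theorem 4.** *Given $n,\nu,D$, there is $\ell$ such that for every $\sigma>0$ there is $\beta>0$ with the following property. Let $\mathcal S$ be $D$-sparse with radii at most $D$. If $X$ is $\nu$-porous and $Y$ is $(\mathcal S,\ell,\sigma)$-admissible on $[h,1]$, then*
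$$\|1_{X(h)}\mathcal B_h1_{Y(h)}\|\le Ch^\beta,\qquad C=C(n,\nu,D,\sigma,\chi).$$

## 2. The Fourier transform

Let $\mathcal F$ be the unitary Fourier transform and put $\mathbf n(E,F)=\|1_E\mathcal F1_F\|$. This quantity is symmetric, and it is monotone and subadditive in each set. It is unchanged by translating either set and by $(E,F)\mapsto(tE,t^{-1}F)$. Covering by translates gives
$$\mathbf n(E(Kr),F)\le CK^n\,\mathbf n(E(r),F),\qquad K\ge1.\tag{1}$$
We say that $f$ has spectrum in $F$ if $\hat f$ vanishes outside $F$. Fix a Schwartz function $\phi\ge0$ of integral one with spectrum in $B(0,1)$.

### 2.1. Unique continuation at line-porous frequencies

**Lemma 5.** *Let $0<\sigma<1$. There are $m\in\mathbb N$, a set $I$ of $2m$ positive integers, and $\eta\in(0,1/4)$ with the following property.*

*Suppose that every unit ball contains a ball of radius $\sigma$ lying in $\Omega$. Let $G$ be the set of $y\in Y$ such that $Y$ is $\sigma$-line-porous at $(y,e^i)$ for at least $m$ values $i\in I$. If $f$ has spectrum in $Y(1)$, $\|f\|=1$ and $\|1_\Omega f\|\le\eta$, then $\|1_{G(1)}\hat f\|\le1/4$.*

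*Proof.* Put
$$R=1+\sqrt n,\qquad b=\sigma/4,\qquad a=\tfrac b2e^{-\pi/(\sigma b)},\qquad k_\lambda(z)=(\lambda/2\pi)^{n/2}e^{-\lambda z\cdot z/2}.$$

**Step 1: enlarging a ball of smallness.** Let $v$ be a Hilbert-space-valued function on $\mathbb R^n$, depending on a large parameter $\lambda$. Suppose that $\|v\|\le e^{o(\lambda)}$ everywhere and $\|v\|\le e^{-R^2\lambda}$ on $B(0,r)$, where $\sigma/2\le r\le R$. The function $u=k_\lambda*v$ is entire. Suppose also that, for a unit vector $\theta$ and some $|t_0|\le1/\sigma$,
$$\|u(x+it_0\theta)\|\le e^{\lambda t_0^2/2-\lambda\sigma^2/8+o(\lambda)}\qquad(x\in\mathbb R^n).\tag{2}$$
We claim that
$$\|u(s\theta)\|\le e^{-a^2\lambda/8+o(\lambda)}\qquad(0\le s\le r+a/2).\tag{3}$$

Write $z=s+it$. Split the convolution into the parts inside and outside $B(0,r)$. For $s\ge-r$ this gives
$$\|u((r+z)\theta)\|\le e^{\lambda(t^2-\min(s,0)^2)/2+o(\lambda)}.$$
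This proves (3) up to radius $r-a/2$.

It also shows that the subharmonic function
$$\psi(z)=\lambda^{-1}\log\|u((r+z)\theta)\|+\tfrac12\operatorname{Re}z^2$$
is at most $a^2/2+o(1)$ in the strip $-b\le s\le a$. On the segment $t=t_0$ of this strip, (2) gives $\psi\le-b^2+o(1)$. The maximum principle in the two half-strips gives
$$\psi(z)\le\frac{a^2}2-b^2e^{-\pi|t-t_0|/(a+b)}\sin\frac{\pi(a-s)}{a+b}+o(1).$$
For $t=0$ and $|s|\le a/2$, the exponential is at least $2a/b$ and the sine is at least $a/(2b)$. Hence $\psi\le-a^2/2+o(1)$ there, which proves (3).

**Step 2: iteration.** Let $m=\lceil2R/a\rceil$, and choose an integer $q$ with $e^qa^2/10\ge R^2$. Take
$$I=\{i_0+q,i_0+2q,\dots,i_0+2mq\},\qquad\eta=\exp(-e^{q+\max I}),$$
where $i_0$ is large in terms of $n,\sigma$.

Fix $m$ of the scales $e^i$, $i\in I$, say $\lambda_1>\dots>\lambda_m$, and set $\lambda_0=e^q\lambda_1$. All these numbers are comparable to $e^{i_0}$. Let $G'$ be the set of points of $Y$ at which $Y$ is line-porous at each of $\lambda_1,\dots,\lambda_m$. It suffices to show that $\|1_{G'(1)}\hat f\|\to0$ uniformly as $i_0\to\infty$.

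Within distance one of each point of $\mathbb Z^n$, choose a point $p$ with $B(p,\sigma)\subset\Omega$. Call this family $\mathcal P$. The balls $B(p,R)$ cover $\mathbb R^n$. With $f_\xi(x)=e^{-i\xi\cdot x}f(x)$, define $v_j(x)\in L^2(\mathcal P\times G'(2))$ by
$$v_j(x)(p,\xi)=(k_{\lambda_j}*\dots*k_{\lambda_0}*f_\xi)(p+x).$$
Plancherel in $\xi$ gives
$$\|v_0(x)\|^2\le C\int|f(x')|^2\sum_pk_{\lambda_0}(p+x-x')^2\,dx'.$$
Thus all $v_j$ are bounded by $C\lambda_0^{n/2}$. Splitting this integral over $\Omega$ and its complement proves the case $j=0$ of
$$\|v_j\|\le e^{-a^2\lambda_j/10}\ \text{ on }B(0,r_j),\qquad r_j=\min(R,\sigma/2+ja/2).\tag{4}$$

Assume (4) for $j-1$. Put $\lambda=\lambda_j$ and fix $\theta$. Then $\|v_{j-1}\|\le e^{-R^2\lambda}$ on $B(0,r_{j-1})$. For each $\xi\in G'(2)$, line porosity provides $t_0$ in a fixed finite $\sigma/4$-net of $[-1/\sigma,1/\sigma]$ such that
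$$B(\xi-\lambda t_0\theta,\sigma\lambda/2)\cap Y(1)=\emptyset.$$
Partition $G'(2)$ into boundedly many Borel pieces according to $t_0$, and restrict $v_{j-1}$ and $v_j$ to one piece.

The Fourier transform of $(k_{\lambda_j}*\dots*k_{\lambda_0}*f_\xi)(\cdot+it_0\theta)$ at $\zeta$ is bounded by
$$e^{\lambda t_0^2/2}\,e^{-|\zeta+\lambda t_0\theta|^2/(2\lambda)}\,|\hat f(\xi+\zeta)|.$$
It vanishes for $|\zeta+\lambda t_0\theta|<\sigma\lambda/2$. Apply the Sobolev inequality $\sum_p|g(p+x)|^2\le C\|g\|_{H^n}^2$ and integrate in $\xi$. This gives (2) for $u=v_j$ on the piece. Step 1, summed over the pieces, gives (4) for $j$.

Finally $r_m=R$. Integrate the square of (4) over $B(0,R)$ and use Plancherel in $x$:
$$\int_{G'(2)}\int e^{-|\zeta|^2\sum_j1/\lambda_j}|\hat f(\xi+\zeta)|^2\,d\zeta\,d\xi\le Ce^{-a^2\lambda_m/5}.$$
The left side is at least $C^{-1}\|1_{G'(1)}\hat f\|^2$. ∎

### 2.2. Frequencies near spheres

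We use the following estimate of Du–Zhang. Let $W$ be a union of lattice unit cubes in a ball of radius $T$. Suppose that each ball of radius $r\ge1$ contains at most $Ar^\alpha$ of them, where $1\le\alpha\le n$. If $\omega$ is surface measure on the unit sphere, then
$$\|\widehat{g\,d\omega}\|_{L^2(W)}\le C_\epsilon A^{1/n}T^{\alpha/(2n)+\epsilon}\|g\|_{L^2(\omega)}.\tag{5}$$
This is [DuZ, Corollary 1.7], in the spherical form that underlies their Theorem 2.8.

**Lemma 6.** *Let $\Sigma$ be the union of a $D$-sparse family of spheres with radii in $[R/e,R]$. Let $w\le R$ and $\delta\ge1/R$, and let $X$ be $\nu$-porous on $[\delta,1/w]$. Then*
$$\mathbf n(X(\delta),\Sigma(2w))\le C_1\,\delta R\,(w/R)^c,$$
*where $c=c(n,\nu)\in(0,1)$ and $C_1=C_1(n,\nu,D)$.*

*Proof.* Rescale to $R=1$ and put $T=1/w$. We may assume that $T$ is large and $1\le\delta\le T$.

By porosity, a cube with side between $C\delta$ and $T$ can be divided into a fixed number of equal subcubes, one of which misses $W=X(2\delta)$. Iterate this. For some $\alpha=\alpha(n,\nu)\in[1,n)$, at most $C\delta r^\alpha$ unit cubes meet $W$ in any ball of radius $r\in[1,T]$.

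Suppose that $f$ has spectrum in $S(3/T)$ for one sphere $S$. Apply (5) on concentric spheres, and Cauchy–Schwarz in the radius. For every ball $B$ of radius $T$,
$$\|1_{W\cap B}f\|\le C_\epsilon\delta\,T^{-1/2+\alpha/(2n)+\epsilon}\|f\|\le C\delta T^{-c}\|f\|.$$
If $f$ has spectrum in $S(2/T)$, apply this to $f(x)\phi((x-x_0)/T)$ and $B=B(x_0,T)$. Squaring and integrating in $x_0$ gives $\|1_Wf\|\le C\delta T^{-c}\|f\|$. The same bound holds for every translate of $W$.

If $f$ has spectrum in $\Sigma(2/T)$, write $f=\sum_Sf_S$ with disjoint spectra contained in the sets $S(2/T)$. The function $\psi=1_W*\phi$ is at most one, and is bounded below on $X(\delta)$. By sparseness, the spectra of the functions $\psi f_S$ have bounded overlap. Therefore
$$\|1_{X(\delta)}f\|^2\le C\sum_S\int\psi|f_S|^2\le C\delta^2T^{-2c}\|f\|^2.\qquad∎$$

### 2.3. Combining the two estimates

**Proposition 7.** *Given $n,\nu,D$, there is $\ell$ such that for every $\sigma>0$ there are $C$ and $\gamma\in(0,1)$ with the following property. Let $0\le N'\le N$ be integers. Let $X$ be $\nu$-porous on $[e^{-N},1]$, let $\mathcal S$ be $D$-sparse with radii at most $e^N$, and let $Y$ be $(\mathcal S,\ell,\sigma)$-admissible on $[1,e^{N'}]$. Then*
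$$\mathbf n(X(e^{-N}),Y(1))\le Ce^{-\gamma N'}.$$

*Proof.* Put $X_k=X(e^{-k})$ and $b_j=\mathbf n(X_{N+2},Y(e^j))\le1$. Let $\Sigma_k$ be the union of the spheres of $\mathcal S$ with radius in $(e^{k-1},e^k]$. Lemma 6 gives
$$\mathbf n(X_k,\Sigma_k(2e^i))\le C_1e^{-c(k-i)}\qquad(0\le i\le k\le N).\tag{6}$$
Choose an integer $\ell$ with $C_1\sum_{p\ge\ell}e^{-cp}\le1/8$. We may assume $\sigma\le\nu/2$. Take $m,I,\eta$ from Lemma 5, and then a large integer $L\ge2\max I$.

Let $f$ have spectrum in $Y(e^j)$, and let $p\ge L$ with $j+p\le N$. We first show that
$$(1-e^{-p})\|1_{X_{N+2}}f\|\le b_{j+2p+1}\big(\|1_{X_{j+p}}f\|+e^{-p}\|f\|\big).\tag{7}$$
Let $\psi$ be the convolution of the indicator of $X(e^{-j-p}/2)$ with $e^{n(j+2p)}\phi(e^{j+2p}\,\cdot)$. Then $0\le\psi\le1$. Also $\psi\ge1-e^{-p}$ on $X_{N+2}$, and $\psi\le e^{-p}$ outside $X_{j+p}$. Since $\psi f$ has spectrum in $Y(e^{j+2p+1})$, (7) follows.

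Now assume $0\le j\le N'-L$. Decompose
$$f=f_*+\sum_{L<p\le N-j}f_p$$
with disjoint spectra. Here $f_p$ has spectrum in $\Sigma_{j+p}(2e^{j+\max I})$, and $\hat f_*$ vanishes on all these sets. By (6),
$$\|1_{X_{j+p}}f_p\|\le C_1e^{-cp/2}\|f\|.$$

We claim that
$$\|1_{X_{j+L}}f_*\|\le\sqrt{1-\eta^2}\,\|f_*\|.\tag{8}$$
Suppose not, and put $g=f_*/\|f_*\|$ and $g_1=1_{X_{j+L}}g$. Then $\|g-g_1\|\le\eta$. Apply Lemma 5, rescaled by $e^j$, with $\Omega=\mathbb R^n\setminus X_{j+L}$. It gives $\|1_{G(e^j)}\hat g\|\le1/4$, where $G$ is defined using the scales $e^{j+i}$, $i\in I$.

Let $F=\{\hat g\ne0\}\setminus G(e^j)$. Each point of $F$ is within $e^j$ of a point of $Y$ where (S) holds at $m$ or more of these scales. By the definition of $f_*$, the spheres involved have radius at most $e^{j+L}$. So each point of $F$ belongs to at least $m$ of the $2m$ sets
$$F_i=\bigcup_{j+i+\ell\le k\le j+L}\Sigma_k(2e^{j+i}),\qquad i\in I.$$
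By (6) and the choice of $\ell$, we have $\mathbf n(X_{j+L},F_i)\le1/8$. Hence
$$\|1_F\hat g_1\|^2\le\frac1m\sum_{i\in I}\|1_{F_i}\hat g_1\|^2\le\frac1{32}.$$
This gives $1=\|\hat g\|\le1/4+32^{-1/2}+\eta<1$, a contradiction. So (8) holds.

Apply (7) to each $f_p$, and to $f_*$ with $p=L$. We obtain $b_j\le\sum_{p\ge L}\kappa_pb_{j+2p+1}$, where
$$\kappa_L=\frac{\sqrt{1-\eta^2}+e^{-L}}{1-e^{-L}},\qquad\kappa_p=2(C_1+1)e^{-cp/2}\quad(p>L).$$
Since $\eta$ does not depend on $L$, we can fix $L$ so that $\sum\kappa_p<1$. Then choose $\gamma$ with $\sum\kappa_pe^{\gamma(2p+1)}\le1$.

The inequality $b_j\le e^{\gamma(j+L-N')}$ is trivial for $j>N'-L$. It follows for all $j\ge0$ by downward induction. Take $j=0$ and use (1). ∎

## 3. Proof of Theorem 4

By a partition of unity, assume $\operatorname{supp}\chi\subset B_1\times B_2$. Here the $B_i$ are balls of radius $s_0\le1/10$ at distance at least $100s_0$. We may assume that $h$ is small, $X\subset2B_1$ and $Y\subset2B_2$.

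Put $\Phi(x,y)=\log|x-y|$ and
$$J_x(y)=\nabla_x\Phi(x,y)=\frac{x-y}{|x-y|^2}.$$
This is a Möbius map. For $x\in10B_1$, its restriction to $10B_2$ is a constant multiple of a 2-bi-Lipschitz map. The same holds with the balls exchanged.

**Lemma 8.** *For Borel sets $E\subset3B_1$, $F\subset3B_2$ and every $\kappa>0$,*
$$\|1_E\mathcal B_h1_F\|\le C_\kappa h^{-\kappa}\sup_{x\in E}\mathbf n\big(E,h^{-1}J_x(F(h^{1/2}))\big)+C_\kappa h.$$
*The same holds with the two variables exchanged.*

*Proof.* Take $0\le\psi\le1$ equal to one on $F$, supported in $F(h^{1/2})$, with $\partial^\alpha\psi=O(h^{-|\alpha|/2})$. For cubes $Q$ of a grid of side $h^{1/2}$, put $T_Q=1_{E\cap Q}\mathcal B_h\psi$. Then $T_Q^*T_{Q'}=0$ for $Q\ne Q'$.

The kernel of $T_QT_{Q'}^*$ has phase $\Phi(x,y)-\Phi(x',y)$, whose $y$-gradient has size comparable to $|x-x'|$. Each integration by parts gains $h^{1/2}/|x-x'|$. So $T_QT_{Q'}^*=O(h^\infty)$ when the cubes are at distance at least $h^{1/2-\kappa/n}$. By Cotlar–Stein it remains to bound a single $T_Q$.

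Fix $x_0\in E\cap Q$. For $x\in Q$,
$$\Phi(x,y)=\Phi(x_0,y)+(x-x_0)\cdot J_{x_0}(y)+O(h).$$
Absorb the remainder into the amplitude. The new amplitude has bounded derivatives in $h^{-1/2}(x-x_0)$. Cut it off and expand it in a Fourier series in that variable. This writes it as an absolutely summable series of products of bounded functions of $x$ and of $y$. The substitution $\xi=J_{x_0}(y)/h$ turns each term into a Fourier transform, which proves the bound. ∎

Take $c=c(n,\nu)$ from Lemma 6. Take $\ell,\gamma$ from Proposition 7 for the porosity constant $\nu/8$. Put
$$\epsilon=c/8,\qquad\epsilon'=\gamma\epsilon/(2n).$$
Let $Y_0$ be obtained from $Y$ by removing $S(h^{1-\epsilon})$ for every $S\in\mathcal S$ of radius greater than $h^{1/2-\epsilon'}$. The rest of $Y(h)$ is covered by the corresponding sets $S(2h^{1-\epsilon})$. We bound the pieces separately, omitting the factor $h^{-\kappa}$ and the error $O(h)$ of Lemma 8.

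**The set $Y_0(h)$.** For $y\in3B_2$, the set $X'=J_y(X)$ is $\nu/8$-porous on $[Ch,1]$. This follows from the bi-Lipschitz bound; at scales larger than four times its diameter, porosity is automatic.

The set $h^{-1}Y_0$ is admissible on $[1,h^{-\epsilon}]$ using only rescaled spheres of radius at most $h^{-1/2-\epsilon'}$. Use Lemma 8 with the variables exchanged. Then use (1) and Proposition 7 with $e^N\asymp h^{-1/2-\epsilon'}$ and $e^{N'}\asymp h^{-\epsilon}$. The contribution is at most
$$C\sup_y\mathbf n\big(X'(Ch^{1/2}),(h^{-1}Y_0)(1)\big)\le Ch^{\gamma\epsilon-n\epsilon'}=Ch^{\gamma\epsilon/2}.$$

**Spheres with radius in $(h^{1/2-\epsilon'},s_0]$.** Only those meeting $3B_2$ matter, and they lie in $5B_2$. The map $J_x$ sends those with radius in $[s/e,s]$ to a $C$-sparse family with radii comparable to $s$.

Apply Lemmas 8 and 6 with $R\asymp s/h$, $w\asymp h^{-1/2}$ and $\delta=\max(h,1/R)$. The result is $C(h^{1/2}/s)^c$. Summing over a geometric sequence of values of $s$ gives $Ch^{c\epsilon'}$.

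**Spheres with radius in $(s_0,D]$.** Boundedly many of these meet $3B_2$. Fix one, $S$, with centre $o$ and radius $s$. If $x\in X(h)\setminus S(h^{2\epsilon})$, then $J_x(S)$ is a sphere of radius
$$\frac s{\big||x-o|^2-s^2\big|}\in[C^{-1},Ch^{-2\epsilon}].$$
For these $x$, Lemmas 8 and 6 give $Ch^{-2\epsilon}h^{c/2}=Ch^{c/4}$.

It remains to bound $1_{S(h^{2\epsilon})}\mathcal B_h1_{S(2h^{1-\epsilon})}$. The mixed Hessian of $\Phi$ is $-|x-y|^{-2}$ times the reflection in $(x-y)^\perp$. For $x,y\in S$, this reflection maps $T_yS$ onto $T_xS$. Hence $\Phi$ has nondegenerate mixed Hessian on $S\times S$, and uniformly on $S'\times S''$ for nearby concentric spheres.

By Hörmander's $L^2$ estimate for nondegenerate oscillatory integrals, the kernel $e^{i\Phi/h}\chi$ has norm $O(h^{(n-1)/2})$ from $L^2(S'')$ to $L^2(S')$. Cauchy–Schwarz in the two radii gives
$$Ch^{-n/2}h^{(n-1)/2}\big(h^{2\epsilon}h^{1-\epsilon}\big)^{1/2}=Ch^{\epsilon/2}.$$

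All the exponents obtained are positive and independent of $\chi$. Taking $\kappa$ small proves Theorem 4. ∎

## 4. Sets arising from hyperbolic manifolds

Identify $S^*M$ with $SM$. In the upper half-space $\mathbb R^n\times\mathbb R_+$, take the downward unit vector at $(y,r)$, and let $v(y,r)$ be its projection to $SM$. Then $\varphi_tv(y,r)=v(y,e^{-t}r)$. A *horocycle* is a curve of the form $t\mapsto v(y+tr\theta,r)$, $|\theta|=1$, in some such coordinates.

Let $\Pi_1,\dots,\Pi_k$ be compact immersed totally geodesic submanifolds of dimensions between $2$ and $n$. Put $Z=\bigcup S\Pi_i$. Choose coordinates in which no lift of any $\Pi_i$ has $\infty$ on its boundary, and fix a ball $B\subset\mathbb R^n$.

Consider the lifts whose boundary spheres meet $B(1)$. Replace each boundary by the $(n-1)$-sphere with the same centre and radius, and call the resulting family $\mathcal S$.

This family is sparse. Indeed, if a member with radius in $[s/e,s]$ meets $B(y,s)$, then its lift passes within bounded hyperbolic distance of $(y,s)$. By compactness, only boundedly many lifts do so. The radii are also bounded, since the lifts under consideration with radius at least one all meet a fixed compact set.

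For each $\ell$ there is $\delta>0$ such that
$$y\in B,\quad r\le1,\quad d(v(y,r),Z)<\delta\quad\Longrightarrow\quad\text{(S)}.\tag{9}$$
To see this, rescale $(y,r)$ to $(0,1)$. A vector close to the downward vector has endpoints close to $0$ and $\infty$.

Stereographic projection changes the kernel $|x-y|^{i/h}$ only by unimodular factors in each variable and by smooth Jacobians. So Theorem 4 also applies to the corresponding operator on the sphere at infinity.

### 4.1. Proof of Theorem 2

Lee–Oh [LO] prove that the convex core contains only finitely many maximal totally geodesic submanifolds of dimension at least two, and that they are properly immersed. Here the core is compact, so they are compact. Take them as the $\Pi_i$. Choose coordinates in which the limit set $\Lambda$ lies in a ball $B$.

Suppose $y_i\in\Lambda$ and $r_i\to0$. The standard frames at $(y_i,r_i)$ project into a compact part of the frame bundle. Along a subsequence they converge, and $r_i^{-1}(\Lambda-y_i)$ converges to a Möbius image $\Lambda'$ of $\Lambda$. If $\Lambda$ were not porous, some such $\Lambda'$ would have interior. As $\Lambda$ is nowhere dense, it is $\nu$-porous on $(0,1]$ for some $\nu$.

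Fix $\ell$ from Theorem 4. Suppose that $\Lambda$ is admissible on $(0,1]$ for no $\sigma$. Then there are $(y_i,r_i)$ at which both (S) and $1/i$-line-porosity fail. Since $\Lambda$ is bounded, $r_i\to0$. The limit $\Lambda'$ contains a line through $0$, and the vertical plane over this line lies in its convex hull. Hence $\lim v(y_i,r_i)\in Z$, contradicting (9).

So Theorem 4 applies to any two translates of $\Lambda$. Covering by translates gives, for every $\rho<1$, $C'$ and $\chi$,
$$\|1_{\Lambda(C'h^\rho)}\mathcal B_h1_{\Lambda(C'h^\rho)}\|\le Ch^{\beta-2n(1-\rho)}.$$
This is the fractal uncertainty principle of [DZ, Definition 1.1] with exponent $\beta$. By [DZ, Theorem 3], it implies an essential gap of every size less than $\beta$. ∎

### 4.2. Compact manifolds

**Lemma 9.** *Let $M$ be compact and let $K\subsetneq SM$ be closed and flow-invariant. All horocycles contained in $K$ lie in a single set $Z=\bigcup_{i=1}^kS\Pi_i$ as above.*

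*Proof.* By [KM, Theorem 1.2], the closure of the flow-out of a horocycle is $S\Pi$, where $\Pi$ is compact, immersed, totally geodesic and of dimension at least two. It therefore suffices to show that only finitely many such $\Pi$ are maximal subject to $S\Pi\subset K$.

Suppose $\Pi_i$ is an infinite sequence of distinct maximal ones. Each $S\Pi_i$ is the projection of an $SO_0(2,1)$-orbit closure in the frame bundle. By Ratner's theorem [Ra], this closure carries a homogeneous probability measure $m_i$, which is ergodic under a unipotent subgroup.

By Mozes–Shah [MS, Theorem 1.1], a subsequence converges to a homogeneous measure $m$, with $(\operatorname{supp}m_i)g_i\subset\operatorname{supp}m$ for large $i$ and some $g_i\to1$. The support of $m$ is an orbit of a connected group containing $SO_0(2,1)$. Such a group is a copy of some $SO_0(j,1)$ times a compact group centralizing it. So $\operatorname{supp}m$ projects onto some $S\Pi\subset K$.

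For large $i$, a lift of $\Pi_i$ stays within bounded distance of a lift of $\Pi$, and is therefore contained in it. Maximality gives $\Pi_i=\Pi$, a contradiction. ∎

Fix $v_0\in SM$ and a neighbourhood $O$ of the segment $\mathfrak g=\{\varphi_tv_0:-1\le t\le0\}$. By compactness, a thin enough neighbourhood of $\mathfrak g$ contains no horocycle. We can therefore choose compact sets $K_0,K_1$ whose interiors cover $SM$, with compact neighbourhoods $K_0',K_1'$, such that
$$K_0'\cap\mathfrak g=\emptyset,\qquad K_1'\subset O,\qquad K_1'\text{ contains no horocycle}.$$
The set $\varphi_{[0,1]}\big(\bigcap_{j\in\mathbb Z}\varphi_jK_0'\big)$ is closed, flow-invariant and omits $v_0$. Apply Lemma 9 to it, and construct $\mathcal S$ as above.

For a word $\omega$ in $\{0,1\}$ indexed by the integers $-R\le j\le\log(1/h)+R$, put
$$E_\omega=\{y\in B:\ v(y,e^{-j})\in K'_{\omega_j}\text{ for all }j\}.$$

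**Lemma 10.** *There is $\nu>0$ such that, for every $\ell$, there are $R,\sigma$ for which all $E_\omega$ are $\nu$-porous and $(\mathcal S,\ell,\sigma)$-admissible on $[h,1]$. The constants do not depend on $h$.*

*Proof.* Horospheres are dense in $SM$, and $K_i'\ne SM$. By compactness there is $R_0$ such that, for each $i$, every horospherical ball of radius $R_0$ contains a ball of radius $1/R_0$ missing $K_i'$. For a ball of radius $r$, use this at a height $e^{-j}\in(r/(eR_0),r/R_0]$. This gives porosity with $\nu=1/(eR_0^2)$.

For admissibility, it suffices to treat $r=e^{-i}$ with $\ell$ replaced by $\ell+1$. Take $\delta$ from (9). By compactness and the choice of $Z$, there is $R_1$ such that every parametrized horocycle $\zeta$ has two properties:

- $d(\zeta(t),K_1')\ge1/R_1$ for some $|t|\le R_1$.
- If $d(\zeta(0),Z)\ge\delta$, then $d(\varphi_j\zeta(t),K_0')\ge1/R_1$ for some $|t|\le R_1$ and some integer $|j|\le R_1$.

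Take $R>R_1+1$. Let $y\in E_\omega$ and suppose that (S) fails at $(y,e^{-i})$. If $\omega_j=1$ for some $j$ with $|j-i|\le R_1$, use the first property at height $e^{-j}$. Otherwise use the second at height $e^{-i}$.

The map $v(\cdot,e^{-j})$ is $Ce^j$-Lipschitz. So in either case every line through $y$ has a hole of radius $C^{-1}e^{-i}$ within distance $Ce^{-i}$ of $y$. This is line porosity. ∎

## 5. Proof of Theorem 1

Put $P=\sqrt{-\Delta}$ and $U=e^{-iP}$. Extend $\varphi_t$ homogeneously to $T^*M\setminus0$.

**Proposition 11.** *There are $\rho,\beta\in(0,1)$ with the following property. Let $a_0,a_1$ range over a bounded set of smooth symbols. Assume that $|a_i|\le1$ and that $a_i$ is supported where $1/2\le|\xi|\le2$ and $(x,\xi/|\xi|)\in K_i$. With $N=\lfloor\rho\log(1/h)\rfloor$, every product of $2N$ factors of the form $U\mathrm{Op}_h(a_i)$ has norm $O(h^\beta)$.*

*Proof.* We use the stable and unstable quantizations $\mathrm{Op}^s,\mathrm{Op}^u$ of Dyatlov–Zahl, and two facts about them. Both hold for every $\rho<1$, with errors $O(h^{(1-\rho)/2})$.

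*Products* ([DZ, §3], [DJ, Appendix]; see [KM] for this dimension). Index the letters as $w_j$, $-N<j\le N$. Up to unitary factors on both sides, the product equals $\mathrm{Op}^s(a_+)\mathrm{Op}^u(a_-)$, where
$$a_+=\prod_{j>0}a_{w_j}\circ\varphi_j,\qquad a_-=\prod_{j\le0}a_{w_j}\circ\varphi_j.$$
A fixed partition of unity $\sum\psi^2=1$ splits this into the terms $\mathrm{Op}^s(\psi a_+)\mathrm{Op}^u(\psi a_-)$.

*Passage to the boundary* ([DZ, §4.4], as used in [DJ, Proposition 5.7] and [KM, §6.3]). Let $\operatorname{supp}\psi$ be small, and lift it to $T^*\mathbb H^{n+1}$. Let $Y$ be the set of forward endpoints of $\operatorname{supp}(\psi a_+)$. Let $X$ be the set of backward endpoints of $\operatorname{supp}(\psi a_-)$. The corresponding term has norm at most
$$C\sup_{h/8\le h'\le2h}\|1_{X(h^\rho)}\mathcal B_{h'}1_{Y(h^\rho)}\|.\tag{10}$$
No property of $X$ or $Y$ is used in this step. The two factors are conjugated to pseudodifferential operators on $\mathbb R_+\times\mathbb S^n$ supported over $Y$ and $X$. The transition between the two conjugations is $\mathcal B_{h/(2|\xi|)}$, up to a pseudodifferential factor.

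It remains to estimate (10). Near any given vector, choose coordinates as in Section 4 in which both endpoints $y_\pm$ lie in $B$. Dilate the coordinates and take $\operatorname{supp}\psi$ small. Then, for unit vectors $v$ with direction in this support and for $j\ge j_0$, the vector $\varphi_jv$ is as close as we wish to $v(y_+,e^{-j})$. Consequently, after increasing $j_0$,
$$v(y,e^{-j})\in K'_{w_j}\qquad\text{for }y\in Y(h^\rho),\quad j_0\le j\le N-j_0.$$
Fill in the remaining letters in all possible ways. This covers $Y(h^\rho)$ by $O(h^{\rho-1})$ sets $E_\omega$ of Lemma 10, taken with parameter $h/8$.

Likewise, $X(h^\rho)$ is covered by $O(h^{\rho-1})$ sets defined using the reversed sets $-K_i'$ and heights $c'e^{-j}$, for a fixed $c'>0$. These are porous by the first paragraph of the proof of Lemma 10.

Theorem 4 now bounds (10) by $Ch^{\beta_0-2(1-\rho)}$, with $\beta_0>0$ independent of $\rho$. Take $\rho$ close to one. ∎

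The word estimate handles strong damping. Interpolation then transfers the decay to weak damping.

**Proposition 12.** *Let $Q=V$ or $Q=\mathrm{Op}_h(a)^*\mathrm{Op}_h(a)$, as in Theorem 1. There are $\gamma>0$, an integer $T\asymp\log(1/h)$ with $T\le2\log(1/h)$, and a cutoff $\Theta=\vartheta(hP)$ with $0\le\vartheta\le1$ and $\vartheta=1$ near $1$, such that $G(z)=e^{-iP-zQ}\Theta$ satisfies*
$$\|G(s)^T\|\le e^{-\gamma sT}\qquad(0\le s\le1)$$
*for small $h$.*

*Proof.* Let $q\ge0$ be the principal symbol of $Q$, and choose $v_0\in SM$ with $q(v_0)>0$. The average $\bar q=\int_0^1q\circ\varphi_t\,dt$ is positive on $\mathfrak g$. Choose $O$ and $\operatorname{supp}\vartheta$ so small that $\bar q\ge c_0>0$ for directions in $O$ and lengths in $\operatorname{supp}\vartheta$. Let $T=2N$, with $N$ from Proposition 11.

The function $G$ is entire, and $\|G(z)\|\le1$ for $\operatorname{Re}z\ge0$. Egorov's theorem gives, locally uniformly in $z$,
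$$G(z)=U\mathrm{Op}_h\big(e^{-z\bar q}\vartheta(|\xi|)\big)+O(h).$$

Fix a large $z_0>3$. On the disc $\mathbb D=\{2|z-z_0|\le|z+z_0|\}$ we have $\operatorname{Re}z\ge z_0/3$. A partition of unity subordinate to $K_0,K_1$ therefore gives
$$G(z)=U\mathrm{Op}_h(a_0)+e^{-c_0z_0/3}\,U\mathrm{Op}_h(a_1)+O(h),\qquad z\in\mathbb D,$$
with $a_i$ as in Proposition 11. Expanding the power, and taking $z_0$ large and then $h$ small, we get
$$\|G(z)^T\|\le Ch^\beta(1+e^{-c_0z_0/3})^T+O(hT)\le h^{\beta/2},\qquad z\in\mathbb D.$$

The function $\log\|G(z)^T\|$ is subharmonic and nonpositive in the right half-plane. Outside $\mathbb D$, the maximum principle gives
$$\log\|G(z)^T\|\le-\frac\beta2\log(1/h)\,\log_2\Big|\frac{z+z_0}{z-z_0}\Big|.$$
At $z=s\in[0,1]$, the right side is at most $-\beta sT/(2z_0)$. ∎

**Proof of Theorem 1(a).** Take $Q=\mathrm{Op}_h(a)^*\mathrm{Op}_h(a)$. Duhamel's formula and the spectral theorem give
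$$\|G(s)u-e^{-i/h}u\|\le s\|Qu\|+C\|(P-h^{-1})u\|.$$
Set $s=1/T$ and telescope over $T$ steps. By Proposition 12,
$$(1-e^{-\gamma})\|u\|\le\|Qu\|+CT\|(P-h^{-1})u\|.$$
Finally, $\|Qu\|\le C\|\mathrm{Op}_h(a)u\|$ and $\|(P-h^{-1})u\|\le h^{-1}\|(-h^2\Delta-1)u\|$. ∎

**Proof of Theorem 1(b).** Take $Q=V$. By complex conjugation we may assume $\operatorname{Re}\tau=h^{-1}>0$. Suppose that
$$|\operatorname{Im}\tau|\le\gamma_1:=\min(\gamma/2,1/8),\qquad(-\Delta-\tau^2-2i\tau V)u=f.$$
Put $A=\|u\|+\|f\|$. Since $\|(P+\tau)^{-1}\|\le h$,
$$(P-\tau)u=(P+\tau)^{-1}(2i\tau Vu+f)=O(A).$$
Hence $(1-\Theta)u=O(hA)$. Also $(P-\tau)Vu=O(A)$, because $[P,V]$ is bounded. The identity
$$2\tau(P+\tau)^{-1}=1-(P+\tau)^{-1}(P-\tau)$$
now gives $(P-iV-\tau)u=O(hA)$. Therefore $G(1)u=e^{-i\tau}u+O(hA)$.

Iterating $T$ times and using Proposition 12,
$$\|u\|\le e^{(\gamma_1-\gamma)T}\|u\|+CTe^{2\gamma_1T}hA.$$
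Both coefficients tend to zero, so $\|u\|\le\|f\|$ for small $h$. The operator is Fredholm of index zero, so this proves the resolvent bound.

There are no nonzero real eigenfrequencies, by unique continuation. Exponential decay follows from the resolvent bound in a strip by the standard contour deformation and interpolation argument [Ji, §4], which does not depend on the dimension. ∎

## 6. Proof of Theorem 3

Let $d=\dim M$. The statement is invariant under rescaling the metric, so assume that the injectivity radius is large. Let $\psi=\psi_h$ be normalized eigenfunctions, $-h^2\Delta\psi=\psi$, with semiclassical measure $\mu$. Put $\mathcal U=e^{ih\Delta/2}$ and $A(t)=\mathcal U^{-t}A\,\mathcal U^t$.

Fix $\epsilon>0$. We use Anantharaman's construction and dispersive estimate ([An, Proposition 1.3.2 and Theorem 1.3.3], recalled in [R1, §§4.2, 4.3 and 6.2]). They provide:

- a fine partition $M=\bigsqcup M_i$ whose boundaries are $\mu$-null;
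- smooth functions $\pi_i\ge0$ on $M$, with $\sum\pi_i=1$ and $\partial^\alpha\pi_i=O(h^{-\kappa|\alpha|})$ for some $\kappa<1/2$;
- numbers $\lambda(i,j)$ within $\epsilon$ of $\log J^u$ on $M_i\cap\varphi_{-1}M_j$, where the $M_i$ are lifted to $S^*M$.

For a word $\alpha$ of length $m$, put
$$\pi_\alpha=\pi_{\alpha_{m-1}}(m-1)\cdots\pi_{\alpha_0},\qquad\mu_\alpha=\mu\Big(\bigcap_{t=0}^{m-1}\varphi_{-t}M_{\alpha_t}\Big),\qquad\lambda_\alpha=\sum_{t=0}^{m-2}\lambda(\alpha_t,\alpha_{t+1}).$$
Then $\langle\pi_\alpha\psi,\psi\rangle\to\mu_\alpha$ for fixed $\alpha$. Moreover, for every $K$ and all small enough $h$,
$$\|\pi_\alpha\psi\|\le h^{-d}e^{\epsilon|\alpha|-\lambda_\alpha/2}\qquad\text{whenever }|\alpha|\le K\log(1/h).\tag{11}$$

Fix $m$, $K$, and real weights $w_\alpha$ for the words of length $m$. Let $k=\lfloor K\log(1/h)\rfloor$ and define
$$B(z)=\mathcal U^m\sum_{|\alpha|=m}e^{zw_\alpha}\pi_\alpha,\qquad g(z)=\langle B(z)^k\psi,\mathcal U^{mk}\psi\rangle.$$
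The function $g$ is entire and bounded in vertical strips. Since $B(0)=\mathcal U^m$ and $\psi$ is an eigenvector of $\mathcal U$,
$$g(0)=1,\qquad g'(0)=k\sum_\alpha w_\alpha\langle\pi_\alpha\psi,\psi\rangle.\tag{12}$$

**First bound.** Let $\Theta=\vartheta(-h^2\Delta)$, where $0\le\vartheta\le1$ is compactly supported and equal to one near $1$. By the pseudodifferential calculus, multiplication by $\pi_i$ enlarges a bounded spectral window for $-h^2\Delta$ by at most $h^{1/4}$, modulo $O(h^\infty)$. The expansion of $B(z)^k$ has polynomially many words in $1/h$, each of length $O(\log(1/h))$. Hence
$$B(z)^k\psi=(B(z)\Theta)^k\psi+O(h^\infty),\qquad|\operatorname{Re}z|\le1.$$

The operator $\mathcal U^{-m}B(z)\Theta$ is pseudodifferential, uniformly in this strip. Its principal symbol is a cutoff times a convex combination of the numbers $e^{zw_\alpha}$. Apply the sharp Gårding inequality to each of the $k$ factors. For some $b>0$ this gives
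$$|g(z)|\le(1+O(h^b))\,e^{Ck|\operatorname{Re}z|},\qquad|\operatorname{Re}z|\le1.\tag{13}$$

**Second bound.** On $\operatorname{Re}z=1$, expand $B(z)^k$ into words of length $mk$ and apply (11):
$$|g(z)|\le h^{-d}\mathcal Z^k,\qquad\mathcal Z=e^{C_0+\epsilon m}\sum_{|\alpha|=m}e^{w_\alpha-\lambda_\alpha/2}.$$
Here $C_0=\max|\lambda(i,j)|$ accounts for the junctions between blocks. It does not depend on $m$.

**Interpolation.** The three-lines theorem gives
$$\log|g(s)|\le s\big(d\log(1/h)+k\log\mathcal Z\big)+O(h^b),\qquad0\le s\le1.$$
By (13) and Cauchy's estimates, $g'=O(k)$ and $g''=O(k^2)$ on $|z|\le1/k$. At $s=k^{-2}$ we therefore have
$$\log|g(s)|=s\operatorname{Re}g'(0)+O(k^{-2}).$$
Insert (12), multiply by $k$, and let $h\to0$. This yields
$$\sum_\alpha w_\alpha\mu_\alpha\le\frac dK+\log\mathcal Z.$$

Let $K\to\infty$. Then choose $w_\alpha=\lambda_\alpha/2+\log(\mu_\alpha+\delta)$ and let $\delta\to0$. We obtain
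$$-\sum_{|\alpha|=m}\mu_\alpha\log\mu_\alpha\ge\frac12\sum_\alpha\mu_\alpha\lambda_\alpha-\epsilon m-C_0\ge\frac{m-1}2\Big(\int\log J^u\,d\mu-\epsilon\Big)-\epsilon m-C_0.$$
Divide by $m$ and let $m\to\infty$. The left side tends to the entropy of $\varphi_1$ relative to the partition, which is at most $h_{KS}(\mu)$. Letting $\epsilon\to0$ proves Theorem 3. ∎
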